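\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{para}[equation]{}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\wW}{\widetilde W}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\id}{\mathrm{id}}
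\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}
\title[Hypersurfaces and abelian varieties]{Hypersurfaces and the Hodge conjecture for abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brosnan, Fang, Nie and Pearlstein showed that the Hodge conjecture is governed by the singular members of large linear systems. Using degenerations to singular hypersurfaces in a different way, we prove that the Hodge conjecture for smooth hypersurfaces in projective space implies the Hodge conjecture for all complex abelian varieties. It also implies that every smooth hypersurface has a finite-dimensional Chow motive, and that every smooth projective complex variety with algebraic K\"unneth projectors satisfies the Lefschetz standard conjecture. For the first and last of these conclusions, it is enough to assume that smooth cubic hypersurfaces have finite-dimensional motives.
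\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex variety of dimension $n$ with an ample class $\ell$. For $i\le n$, cup product with $\ell^{n-i}$ is an isomorphism
$$
H^i(X,\QQ)\to H^{2n-i}(X,\QQ).
$$
Grothendieck's \emph{Lefschetz standard conjecture} $B(X)$ asserts that the inverse is induced by an algebraic cycle. Write $\epsilon_X\in H^{2n}(X\times X,\QQ)$ for the \emph{sign correspondence}, which acts by $(-1)^i$ on $H^i(X,\QQ)$. It is algebraic if the K\"unneth projectors of $X$ are, and it is the class of the diagonal if $X$ has no odd cohomology.

Both $B(X)$ and the algebraicity of $\epsilon_X$ are cases of the Hodge conjecture. A conjecture of a different kind, due to Kimura~\cite{Kim} and O'Sullivan, asserts that the Chow motive of $X$ is \emph{finite-dimensional}: it is the sum of a motive killed by an exterior power and a motive killed by a symmetric power. This is a statement about rational equivalence, and it is open already for surfaces in $\PP^3$.

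Now suppose that $X$ is a hypersurface in $\PP^{n+1}$. Then $B(X)$ holds trivially, and the Hodge filtration is described by the Jacobian ring. The following is therefore one of the most concrete cases of the Hodge conjecture.

\begin{conjecture}\label{c.Main}
Every rational Hodge class on a smooth hypersurface in a complex projective space is algebraic.
\end{conjecture}

Our main result is that this case contains much more than it appears to.

\begin{theorem}\label{t.Main}
Conjecture~\ref{c.Main} implies each of the following statements.
\begin{enumerate}
\item The Chow motive of every smooth complex projective hypersurface is finite-dimensional.
\item Every smooth projective complex variety $X$ for which $\epsilon_X$ is algebraic satisfies $B(X)$.
\item The Hodge conjecture holds for every complex abelian variety.
\end{enumerate}
\end{theorem}

We prove (i) first. Only a part of it is needed for the rest.

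\begin{theorem}\label{t.Cubic}
If every smooth complex cubic hypersurface has a finite-dimensional Chow motive, then statements (ii) and (iii) of Theorem~\ref{t.Main} hold.
\end{theorem}

Building on work of Thomas~\cite{Tho} and of Green and Griffiths~\cite{GG}, Brosnan, Fang, Nie and Pearlstein~\cite{BFNP} proved that the Hodge conjecture is equivalent to the existence of singularities of certain normal functions. These singularities are found at singular members of a linear system of large degree. Theirs is an equivalence between two statements about all varieties, and it leaves open how much would be gained by carrying out the program for a restricted class such as hypersurfaces. We know of no way to place the cohomology of a general abelian variety in that of a smooth hypersurface, and our proof does not provide one. What we carry to the singular members of the linear system is a \emph{relation} among cycles, namely the vanishing of an exterior power.

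The Hodge conjecture for abelian varieties is known in dimension at most five, by work of Markman~\cite{Mk}, and for abelian varieties of CM type, by a recent preprint of OpenAI~\cite{OAI}. The CM case is not known to imply the general one~\cite[2.3]{Mi2}. Abdulali~\cite{Abd} and Andr\'e~\cite{And} deduced the general case from $B(X)$ for total spaces of abelian schemes, and we use their argument at the last step. Ayoub~\cite[\S5]{Ay2} used nearby cycles to reduce the Schur-finiteness of all motives to that of smooth hypersurfaces. Bondarko~\cite{Bo2} applied weight complexes to the motives of hyperplane sections of affine varieties in order to derive consequences of the conservativity conjecture. Both of these ideas are used below.

Two intermediate results may be useful elsewhere. Theorem~\ref{t.wl} is a form of the weak Lefschetz theorem in Voevodsky's category, valid under the hypothesis on cubics. Proposition~\ref{p.Remove} is unconditional. It says that, if $\epsilon_X$ is algebraic, then in proving $B(X)$ one may use the sign correspondences of iterated ample sections of $X$ as if they were algebraic.

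The paper is arranged as follows. In \S\ref{s.Nearby}, we collect what we need about nearby cycles and weight complexes. In \S\ref{s.Det}, we use Conjecture~\ref{c.Main} to trivialize the determinant of the cohomology of a cyclic cover, and deduce Theorem~\ref{t.Main}(i). In \S\ref{s.WL}, we prove the weak Lefschetz theorem. In \S\ref{s.Sign} and \S\ref{s.HC}, we prove the two parts of Theorem~\ref{t.Cubic}.

\subsection*{Notation}
All fields have characteristic $0$. We write $\DM(S)$ for the category of constructible motives over $S$, with its six operations~\cite{Ay1,CD}. Coefficients are in $\QQ$, except where we say that they are in $\Qb$. For a variety $p:U\to\operatorname{Spec}k$ and $\mathcal K\in\DM(U)$, we set $h(U,\mathcal K)=p_*\mathcal K$ and $h_c(U,\mathcal K)=p_!\mathcal K$, omitting $\mathcal K$ when it is the unit. We put $\LL=\QQ(-1)[-2]$. Chow motives form the full subcategory of $\DM(k)$ consisting of summands of sums of objects $h(Y)\otimes\LL^i$ with $Y$ smooth and projective. The \emph{realization} is the Betti realization. We write $V(f)$ for the zero locus of $f$ and $\Alt_s\in\QQ[\mathfrak S_s]$ for the antisymmetrizing idempotent.

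An object $C$ is \emph{even} if $\Lambda^sC=0$ for some $s$. This property is inherited by summands, is preserved by tensor functors, and can be tested after extending the base field or the coefficients. For a smooth hypersurface $Y$ of dimension $n$, we have $h(Y)=\bigoplus_{i=0}^n\LL^i\oplus h_{\rm prim}(Y)$, and $h(Y)$ is finite-dimensional if and only if $h_{\rm prim}(Y)[n]$ is even~\cite{Kim}.

\begin{remark}
Our theorems are implications, and we prove no new case of the Hodge conjecture outright. We have also been unable to remove the hypothesis on $\epsilon_X$ from Theorem~\ref{t.Main}(ii). On the other hand, Conjecture~\ref{c.Main} is used only for the explicit classes in the proof of Lemma~\ref{l.Det}.
\end{remark}

\section{Nearby cycles and weight complexes}\label{s.Nearby}

\begin{para}
Let $f$ be a unit on $U$ and let $\alpha\in\frac1m\ZZ/\ZZ$. The \emph{Kummer motive} $[f^\alpha]\in\DM(U)$ is the eigenspace, for the character $\zeta\mapsto\zeta^{m\alpha}$ of $\mu_m$, in the direct image of the unit under the cover $y^m=f$. Unless $2\alpha=0$, we assume here that $\Qb\subset k$ and take coefficients in $\Qb$. For $\alpha\ne0$ and $u$ the coordinate on $\Gm$, we have
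\begin{equation}\label{e.Gm}
h_c(\Gm,[u^\alpha])=h(\Gm,[u^\alpha])=0,
\end{equation}
because $\mu_m$ acts trivially on the motive of $\Gm$.
\end{para}

\begin{lemma}\label{l.Clean}
Let $j:U\to P$ be the complement of a simple normal crossing divisor in a smooth variety, and let $\mathcal K$ be a tensor product of Kummer motives on $U$. If $\mathcal K$ has non-trivial monodromy around a component $D_1$ of the divisor, then $j_*\mathcal K$ restricts to zero on $D_1$.
\end{lemma}

\begin{proof}
Working \'etale locally, we may assume that $\mathcal K=\bigotimes[x_i^{\alpha_i}]$, where the $x_i$ are equations of the components and $\alpha_1\neq0$. Then $j_*\mathcal K$ is an eigenspace in the direct image of $j'_*\Qb$, where $j'$ is the pull-back of $j$ to a cover $x_i=z_i^m$. By purity, the restriction of $j'_*\Qb$ to a stratum in $V(z_1)$ is the exterior algebra on the classes of those $z_i$ which vanish there. The substitution $z_1\mapsto\zeta z_1$ fixes the stratum pointwise. It also fixes these classes, since the class of $\zeta$ is torsion. So the eigenspace vanishes on every stratum of $D_1$.
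\end{proof}

\begin{para}\label{p.Clean}
For $U$ smooth, we call $(U,[f^\alpha])$ \emph{clean} if $h_c(U,[f^\alpha])\to h(U,[f^\alpha])$ is an isomorphism. This map factors through the motive of a smooth compactification of the cover $y^m=f$, so in the clean case both sides are Chow motives. If $U$ is also affine, their realization is concentrated in degree $\dim U$, by Artin vanishing and duality.
\end{para}

The next statement summarizes results of Ayoub; see \cite[\S\S3.3, 3.5]{Ay1}, \cite[\S4]{Ay3} and \cite[\S10]{Ay4}.

\begin{fact}\label{f.Psi}
Let $\mathcal X$ be quasi-projective over $\Aff^1=\operatorname{Spec}k[t]$, with generic fiber $\mathcal X_\eta$ and fiber $\mathcal X_0$ over $0$. There is a triangulated functor $\Psi:\DM(\mathcal X_\eta)\to\DM(\mathcal X_0)$ with the following properties.
\begin{enumerate}
\item It commutes with projective push-forward and smooth pull-back.
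\item For $\mathcal X=\Aff^1$, it is a symmetric monoidal functor $\DM(k(t))\to\DM(k)$.
\item For $k=\CC$, its realization is the usual nearby cycle functor.
\item If $\mathcal X$ is semistable, $W$ is a component of $\mathcal X_0$, and $v:W^\circ\to W$ is the complement of the other components, then $(\Psi\QQ)|_W=v_*\QQ$.
\end{enumerate}
\end{fact}

\begin{para}\label{p.Grading}
Suppose that $k$ is algebraically closed and that coefficients are in $\Qb$. Let $i$ and $j$ be the inclusions of the special and generic fibers. The description of $\Psi$ by the logarithm motive (\cite[\S3.6]{Ay1}, \cite[\S11]{Ay4}) reads
$$
\Psi M=\bigoplus_{\alpha\in\QQ/\ZZ}\Psi_\alpha M,\qquad
\Psi_\alpha M=i^*j_*\bigl(M\otimes[t^{-\alpha}]\otimes\Log\bigr).
$$
Here $\Log$ is a colimit of successive extensions of Tate twists of the unit. This is the decomposition by eigenvalues of monodromy. The monoidal structure of $\Psi$ comes from the multiplication on $\bigoplus_\alpha[t^{-\alpha}]\otimes\Log$, so it respects the grading. If $M$ comes from $\DM(k)$, then $\Psi(M\otimes[t^\beta])$ is $M$, placed in degree $\beta$.
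\end{para}

The following is due to Bondarko~\cite{Bo1}; for the monoidal structure see~\cite{Aok}.

\begin{fact}\label{f.Weight}
There is a symmetric monoidal triangulated functor $C\mapsto C^\bullet$ from $\DM(k)$ to the bounded homotopy category of Chow motives, which is the identity on Chow motives. For $k=\CC$, there is a spectral sequence $E_1^{pq}=H^q(C^p)\Rightarrow H^{p+q}(C)$, and it degenerates at $E_2$.
\end{fact}

\section{Determinants and finite-dimensionality}\label{s.Det}

In this section we assume Conjecture~\ref{c.Main} and prove Theorem~\ref{t.Main}(i). Coefficients are in $\Qb$.

\begin{para}\label{p.Setup}
Let $Y\subset\PP^{N-1}$ be a smooth hypersurface, defined by a form $F(x_1,\dots,x_N)$ of degree $e$ over a countable algebraically closed field $k_0\subset\CC$. We may assume $N,e\ge2$. Put $\mu=(e-1)^N$ and $s=\mu+1$. Choose an integer $d>\max(e,2s)$, put $r=(d-1)^N$, and choose a prime $m>r$. Note that $s\le r$ and that $m$ does not divide $2de$.

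Let $\Pol$ be the affine space of polynomials of degree at most $d$ in $x_1,\dots,x_N$. For a non-zero polynomial $f$, let $E_f$ be the cover $y^m=f$ of $\Aff^N\setminus V(f)$, and set
$$
M(f)=h_c\bigl(\Aff^N\setminus V(f),[f^{1/m}]\bigr)[N].
$$
Call $f\in\Pol$ \emph{general} if its homogenization $\tilde f(x_0,\dots,x_N)$ of degree $d$ defines a smooth hypersurface transverse to all coordinate subspaces. In that case Lemma~\ref{l.Clean} shows that the pair defining $M(f)$ is clean. The realization of $M(f)$ is then concentrated in degree $0$. Its dimension is $r$, since $V(f)$ has Euler characteristic $1+(-1)^{N-1}r$.

Let $K=k_0(\Pol)$, and embed an algebraic closure $k$ of $K$ in $\CC$ over $k_0$. Let $g\in\Pol(K)$ be the generic polynomial, and put $M=M(g)\in\DM(K)$.
\end{para}

The first lemma is a variant of the inductive structure of Fermat varieties~\cite{SK}.

\begin{lemma}\label{l.Product}
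The Hodge conjecture holds for every product of smooth hypersurfaces of the same degree.
\end{lemma}

\begin{proof}
Let $Y_1=V(F_1)\subset\PP^a$ and $Y_2=V(F_2)\subset\PP^b$ be smooth of degree $c\geq2$. Then $Z=V(F_1+F_2)\subset\PP^{a+b+1}$ is smooth. Its blow-up $\widetilde Z$ along $Y_1\sqcup Y_2$ is the divisor $u^cF_1+v^cF_2=0$ in a $\PP^1$-bundle over $\PP^a\times\PP^b$. It contains, as a divisor, the restriction $J$ of that bundle to $Y_1\times Y_2$, and the normal bundle of $J$ in $\widetilde Z$ has degree $-c$ on the fibers. So $J$ defines maps
$$
h(Y_1\times Y_2)\otimes\LL\to h(\widetilde Z)\to h(Y_1\times Y_2)\otimes\LL
$$
with composition $-c$. By the blow-up formula and induction, the motive of a product of smooth hypersurfaces of degree $c$ is a summand of a sum of twists of motives of such hypersurfaces. Now apply Conjecture~\ref{c.Main}.
\end{proof}

\begin{lemma}\label{l.Det}
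There are morphisms $a:\Theta\to\Lambda^rM$ and $b:\Lambda^rM\to\Theta$ in $\DM(K)$ such that the realization of $ab$ is the identity, where $\Theta$ is the tensor product of a motive defined over $k_0$ and an Artin motive of rank one.
\end{lemma}

\begin{proof}
For $f$ general, the hypersurface
$$
Y_f=V\bigl(w^{md}-\tilde f(x_0^m,\dots,x_N^m)\bigr)\subset\PP^{N+1}
$$
is smooth. The functions $(x_i/x_0)^m$ and $(w/x_0)^d$ define a finite surjective map from its open subset $x_0w\ne0$ to $E_f$. Every non-trivial eigenspace of $\mu_m$ in $h_c(E_f)$ is clean, so their sum is a summand of $h(Y_f)$, defined with rational coefficients. Its realization $H_f$ is a Hodge structure and a vector space of dimension $r$ over $\QQ(\mu_m)$.

The top exterior power of $H_f$ over $\QQ(\mu_m)$ is a summand of $H^{rN}(Y_f^r,\QQ)$. As $f$ varies it forms a variation of Hodge structure. Each Hodge component is a sum of eigenlines for $\QQ(\mu_m)$, and is therefore flat. So parallel transport from a general $f_1\in\Pol(k_0)$ to $g$ is an isomorphism of Hodge structures. By Lemma~\ref{l.Product}, this isomorphism and its inverse are algebraic. Taking eigenspaces, we obtain morphisms
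$$
a:\Lambda^rM(f_1)\to\Lambda^rM,\qquad b:\Lambda^rM\to\Lambda^rM(f_1)
$$
with mutually inverse realizations. We may take them to be defined over $k$.

The Galois group of $k/K$ acts with finite orbits on the two spaces of morphisms, and preserves homological equivalence. Modulo homological equivalence both spaces are lines, on which it acts by characters $\delta$ and $\delta^{-1}$. Replace $a$ and $b$ by their components for these characters. They then descend to $K$ after $\Lambda^rM(f_1)$ is twisted by the corresponding Artin motive.
\end{proof}

For curves, the algebraicity of determinant classes of this kind goes back to Schoen~\cite{Sch}. The next lemma is proved by Voisin's method of spreading out~\cite{Voi}; see also~\cite{FLV}.

\begin{lemma}\label{l.Generic}
The algebra $\End_{\DM(K)}(M^{\otimes s})$ is spanned by the permutations of the factors.
\end{lemma}

\begin{proof}
By cleanness, this algebra is an eigenspace for $\mu_m^{2s}$ in
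$$
\Hom\bigl(h_c(E_g^s),h(E_g^s)\bigr)=\CH^{Ns}(E_g^{2s})\otimes\Qb.
$$
The character is a fixed non-trivial $\chi$ on $s$ of the factors and $\chi^{-1}$ on the others. The variety $E_g^{2s}$ is the generic fiber over $\Pol$ of
$$
\mathcal E=\bigl\{(f,(p_i,y_i)_{i\le 2s})\in\Pol\times(\Aff^N\times\Gm)^{2s}\ :\ y_i^m=f(p_i)\bigr\},
$$
so its Chow group is a quotient of $\CH^{Ns}(\mathcal E)$.

Stratify $\mathcal E$ by the partition of the indices which records the coincidences among the $p_i$. Since $d\geq 2s$, any $2s$ or fewer distinct points impose independent conditions on $\Pol$. Therefore the stratum of a partition with $c$ blocks has codimension $N(2s-c)$, and each of its components is an affine bundle over an open subset of $(\Aff^N\times\Gm)^c$. The Chow groups of such a component are generated by its fundamental class. Hence $\CH^{Ns}(\mathcal E)$ is generated by the closures of the components of the strata with $c=s$.

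Each component is stable under the diagonal $\mu_m$ of every block. So a partition contributes to our eigenspace only if the product of the characters in each block is trivial. In particular no block is a singleton. Since there are $s$ blocks and $\chi^2\ne1$, each block consists of one index of each kind. The corresponding components are graphs of elements of $\mu_m^s\rtimes\mathfrak S_s$, and these act on $M^{\otimes s}$ as multiples of permutations.
\end{proof}

Regard $ab$ as an endomorphism of $M^{\otimes r}$, and let $\phi\in\End(M^{\otimes s})$ be its partial trace over the last $r-s$ factors. By Lemma~\ref{l.Generic}, $\phi\Alt_s$ is a scalar multiple of $\Alt_s$. We can compute the scalar in the realization, where $ab=\Alt_r$ and $M$ has dimension $r$. We find that
\begin{equation}\label{e.Key}
\Alt_s=\binom rs\,\phi\Alt_s\qquad\text{in }\End_{\DM(K)}(M^{\otimes s}).
\end{equation}
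This is an identity modulo rational equivalence, so we can specialize it to a singular hypersurface.

\begin{para}\label{p.Degenerate}
By Bertini's theorem, we can choose $f_0\in\Pol(k_0)$ of degree $d$, with lowest homogeneous term $F$, such that the projective closure of $V(f_0)$ is smooth away from the origin and transverse to the hyperplane at infinity. The polynomial $f_t=f_0+t^eg$ is generic over $k_0$, so it defines an embedding $K\to k(t)$. We use this embedding to regard $M$, $\Theta$, $a$ and $b$ as defined over $k(t)$.
\end{para}

\begin{lemma}\label{l.Limit}
We have $\Psi M=C_0\oplus C_1$, where $C_0=M(f_0)$ has degree $0$ and $C_1=M(F+g(0))$ has degree $e/m$ for the grading of~\eqref{p.Grading}. Both are defined by clean pairs. Their realizations are concentrated in cohomological degree $0$ and have dimensions $r-\mu$ and $\mu$.
\end{lemma}

\begin{proof}
Blow up $\PP^N\times\Aff^1$ at $(0,0)$. The fiber over $0$ is the union of the strict transform $P_0$ and the exceptional divisor $P_1\cong\PP^N$. Let $H$ be the hyperplane at infinity and let $D$ be the strict transform of the closure of $V(f_t)$. Then $D\cap P_1=V(F+g(0)t^e)$ is smooth and transverse to $P_0\cap P_1$. So $P_0+P_1+H+D$ has simple normal crossings near $t=0$. The exponents of $[f_t^{1/m}]\otimes[t^{-\alpha}]$ along the four components are
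$$
-\alpha,\qquad e/m-\alpha,\qquad -d/m,\qquad 1/m.
$$
By Lemma~\ref{l.Clean}, the motive on $P_0\cup P_1$ which computes $\Psi_\alpha M$ vanishes along every component with non-zero exponent. It is therefore zero unless $\alpha=0$ or $\alpha=e/m$. In these two cases it is the extension by zero of its restriction to the open stratum of $P_0$ or $P_1$ respectively. There the family is smooth and the Kummer motive is unramified, so the restriction is $[f_0^{1/m}]$ or $[(F+g(0))^{1/m}]$. This gives the decomposition.

Cleanness follows from Lemma~\ref{l.Clean} on $P_0$ and $P_1$. The dimension of $C_1$ is computed as in~\eqref{p.Setup}, and the two dimensions add up to $r$ because $\Psi$ is a tensor functor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.Main}(i)]
An Artin motive of rank one over $k(t)$ is of the form $[t^\beta]$ on a punctured \'etale neighborhood of $0$. So $\Psi\Theta$ is homogeneous of some degree $\beta$. The trace of $ab$ is $1$, so the realization of $\Psi(b)$ is non-zero. By Lemma~\ref{l.Limit}, the realization of $\Lambda^r\Psi M$ is a line of degree $\mu e/m$. Hence $\beta=\mu e/m$.

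Expand $(\Psi M)^{\otimes r}$ as a sum of tensor products of copies of $C_0$ and $C_1$. A term with $i$ copies of $C_1$ has degree $ie/m$. Since $m$ is a prime larger than $r$ and $e$, the map $\Psi(b)$ kills this term unless $i=\mu$. As $s>\mu$, it kills $C_1^{\otimes s}\otimes(\Psi M)^{\otimes(r-s)}$. Therefore $\Psi(\phi)$ kills $C_1^{\otimes s}$, and \eqref{e.Key} gives
$$
\Lambda^sC_1=0.
$$

It remains to find the motive of $Y$ in $C_1$. The group $\mu_e$ acts on $C_1$ by scaling $\Aff^N$. The quotient $\Aff^N/\mu_e$ is obtained from the total space $R$ of $\mathcal O_{\PP^{N-1}}(-e)$ by contracting the zero section, and $F$ is a function on $R$ which is linear on the fibers. Let $\mathcal K$ be the extension by zero of $[(F+g(0))^{1/m}]$ to $R$. By~\eqref{e.Gm}, the part of $R$ over $\PP^{N-1}\setminus Y$ contributes nothing to $h_c(R,\mathcal K)$. Over $Y$, and on the zero section, $\mathcal K$ is constant. So $h_c(R,\mathcal K)=h(Y)\otimes\LL$, and the contraction gives a distinguished triangle
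$$
C_1^{\mu_e}[-N]\to h(Y)\otimes\LL\to\bigoplus_{i=1}^{N-1}\LL^i\to C_1^{\mu_e}[1-N].
$$
The first three terms are Chow motives, so the last map is zero. Thus $h(Y)\otimes\LL$ is the sum of Tate motives and a shift of an even motive, and $h(Y)$ is finite-dimensional.
\end{proof}

\section{Weak Lefschetz}\label{s.WL}

From now on we assume only the hypothesis of Theorem~\ref{t.Cubic}. By the Lefschetz principle, it holds for smooth cubics over every field of characteristic $0$.

\begin{para}\label{p.Pencil}
Let $W$ be a smooth projective complex variety of dimension $n\ge1$, and let $L$ be a very ample line bundle such that the class of the tangent bundle satisfies
\begin{equation}\label{e.Tangent}
[\mathcal T_W]-n\in([L]-1)\,K_0(W).
\end{equation}
Choose general sections $s_0,s_1$ of $L$, and put $D=V(s_0)$ and $Z=V(s_0,s_1)$. Let $\wW\to\PP^1$ be the pencil obtained by blowing up $Z$. We regard $D$ as a fiber of $\wW$.
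\end{para}

\begin{theorem}\label{t.wl}
The canonical map $h_c(\wW\setminus D)\to h(\wW\setminus D)$ factors through an object $C\in\DM(\CC)$ such that
\begin{enumerate}
\item $C[n]$ is even;
\item the realization of $C$ is concentrated in degree $n$;
\item $C$ is a summand of an extension of $h(\wW\setminus D)$ by $h_c(\wW\setminus D)$.
\end{enumerate}
\end{theorem}

We reach $C$ from smooth cubics by three successive degenerations.

\begin{definition}
A smooth quasi-projective variety $E$ of pure dimension $n$ is \emph{good} if $h_c(E)\to h(E)$ factors through an object $C$ with $C[n]$ even.
\end{definition}

Open subsets of good varieties are good.

\begin{lemma}\label{l.Special}
Let $\mathcal E\to\Aff^1$ be smooth and quasi-projective. Then the canonical map $h_c(\mathcal E_0)\to h(\mathcal E_0)$ factors through $\Psi h_c(\mathcal E_\eta)\to\Psi h(\mathcal E_\eta)$. In particular, $\mathcal E_0$ is good if $\mathcal E_\eta$ is.
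\end{lemma}

\begin{proof}
Let $j$ be an open immersion of $\mathcal E$ in a projective $\Aff^1$-scheme. By Fact~\ref{f.Psi}, the map $\Psi j_{\eta!}\QQ\to\Psi j_{\eta*}\QQ$ restricts to the identity of $\QQ$ on $\mathcal E_0$. By adjunction, the canonical map $j_{0!}\QQ\to j_{0*}\QQ$ factors through it. Now push forward to a point.
\end{proof}

\begin{lemma}\label{l.Cubic}
The smooth locus of an affine hypersurface of degree at most $3$ and dimension $n\ge1$ is good.
\end{lemma}

\begin{proof}
Add $t$ times a general cubic to the equation. By Lemma~\ref{l.Special}, we are reduced to the affine part $E$ of a smooth projective cubic $Y$. The map $h_c(E)\to h(E)$ factors through $h(Y)$. The projector onto the Tate part of $h(Y)$ is $\frac13\sum\ell^i\times\ell^{n-i}$, with $\ell$ the hyperplane class, and it vanishes on $E\times E$. So the map factors through $h_{\rm prim}(Y)$.
\end{proof}

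\begin{proposition}\label{p.Double}
Let $U$ be a smooth affine variety of dimension $n\geq1$ with stably trivial tangent bundle, and let $g$ be a unit such that $(U,[g^{1/2}])$ is clean. Then $h_c(U,[g^{1/2}])[n]$ is even.
\end{proposition}

\begin{proof}
Embed $U$ as a closed subvariety of $\Aff^N$ so that $g$ is one of the coordinates. The conormal bundle is stably trivial, so after increasing $N$ it is trivial. Choose $f_1,\dots,f_c$ in the ideal of $U$ which form a basis of it. Near $U$, these functions have independent differentials and define $U$. By repeatedly adjoining a coordinate $z$ and an equation $z-x_ix_j$, we can arrange that every $f_i$ has degree at most $2$.

Consider the family over $\Aff^1$ defined in $\Aff^N\times\Aff^{2c+1}$ by
$$
f_i(x)=tu_i\quad(1\le i\le c),\qquad v_0^2+\sum_{i=1}^cu_iv_i=g(x).
$$
Its generic fiber is the hypersurface $tv_0^2+\sum f_iv_i=tg$, of degree at most $3$. Its special fiber contains, as an open subset along which the family is smooth, the variety
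$$
E=\Bigl\{v_0^2+\sum u_iv_i=g\Bigr\}\subset U\times\Aff^{2c+1}.
$$
By Lemmas~\ref{l.Special} and~\ref{l.Cubic}, $E$ is good.

Let $\widetilde U$ be the cover $y^2=g$ and let $Q$ be the affine quadric $v_0^2+\sum u_iv_i=1$. Then $E=(\widetilde U\times Q)/\{\pm1\}$. The involution $-1$ of $Q$ extends to a reflection of the split projective quadric $\overline Q$ which fixes the section at infinity pointwise. Hence the anti-invariant parts of $h_c(Q)$, $h(\overline Q)$ and $h(Q)$ are all identified with $\LL^c$. It follows that the anti-invariant part of $h_c(E)\to h(E)$ is the isomorphism
$$
h_c(U,[g^{1/2}])\otimes\LL^c\to h(U,[g^{1/2}])\otimes\LL^c.
$$
An isomorphism which factors through $C$ exhibits its source as a summand of $C$. Since $\dim E=n+2c$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.wl}]
Let $\mathcal C\subset\PP^2\times\Aff^1$ be the family of conics $y^2=s_0^2-ts_1^2$, viewed as a family of double covers of $\PP^1$. Put $\mathcal W=\wW\times_{\PP^1}\mathcal C$. Since $\wW\to\PP^1$ is smooth along $D$, the family $\mathcal W$ is semistable at $t=0$. Its special fiber consists of two copies of $\wW$ meeting along $D$, which are exchanged by $y\mapsto-y$. Let $h(\mathcal W_\eta)^-$ be the anti-invariant part, and put
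$$
C=\Psi\bigl(h(\mathcal W_\eta)^-\bigr).
$$
Applying Lemma~\ref{l.Special} to the smooth locus of $\mathcal W\to\Aff^1$ and taking anti-invariant parts gives the required factorization. Property (iii) follows from Fact~\ref{f.Psi}(iv) and the localization triangle for one component of $\mathcal W_0$.

Over $\CC(\sqrt t)$, put $D_\pm=V(s_0\pm\sqrt t\,s_1)$ and $g=(s_0-\sqrt t\,s_1)/(s_0+\sqrt t\,s_1)$. The cover $\mathcal W_\eta\to\wW$ is branched along the smooth fibers $D_\pm$. So the pair $(\wW\setminus(D_+\cup D_-),[g^{1/2}])$ is clean, with motive $h(\mathcal W_\eta)^-$. The exceptional divisor meets this open set in $Z\times\Gm$, with $g$ as the coordinate on $\Gm$. By~\eqref{e.Gm}, we can remove it without changing $h_c$ or $h$. What remains is the affine variety $U=W\setminus(D_+\cup D_-)$. Since $L$ is trivial on $U$, its tangent bundle is stably trivial by~\eqref{e.Tangent}.

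Thus $h(\mathcal W_\eta)^-[n]$ is even by Proposition~\ref{p.Double}, and its realization is concentrated in degree $0$ by~\eqref{p.Clean}. Properties (i) and (ii) now follow from Fact~\ref{f.Psi}.
\end{proof}

Condition~\eqref{e.Tangent} can always be achieved on a generically finite cover.

\begin{lemma}\label{l.Cover}
Let $X$ be a smooth projective complex variety of dimension $n\ge1$. There is a smooth $n$-dimensional variety $W\subset X\times\PP^c$ which is the zero locus of a section of an ample vector bundle of rank $c$, surjects onto $X$, and satisfies~\eqref{e.Tangent} for some very ample $L$.
\end{lemma}

\begin{proof}
Let $A$ be very ample on $X$. Then $n+1$ general sections of $A$ give a surjection $(A^{-1})^{\oplus(n+1)}\to\mathcal O_X$. Let $\mathcal R$ be its kernel, and let $\mathcal F=\mathcal T_X\oplus\mathcal R^{\oplus(n+1)}$, a bundle of rank $c=(n+1)^2-1$. Put $L=A\boxtimes\mathcal O(1)$ on $X\times\PP^c$. For $a\gg0$, the bundle $\mathcal F\otimes L^a$ is ample and globally generated. Let $W$ be the zero locus of a general section. It is smooth, and has degree $a^c$ over $X$. Modulo $[L]-1$ we have $[\mathcal O(1)]\equiv[A^{-1}]$, and hence
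$$
[\mathcal T_W]\equiv[\mathcal T_X]+(c+1)[A^{-1}]-1-[\mathcal F]=n.\qedhere
$$
\end{proof}

\section{The sign correspondence}\label{s.Sign}

In this section, varieties are smooth, projective, complex and of pure dimension, and we omit Tate twists in cohomology. We first prove $B(X)$ with some sign correspondences adjoined to the algebraic classes. We then show that they can be removed.

\begin{para}\label{p.T}
Let $T$ be a finite list of varieties. Imitating the definition of motivated cycles~\cite{And}, we call a class on $Y$ \emph{$T$-algebraic} if it is a sum of classes
$$
\pr_{Y*}(z\cup\pr_{R\times R}^*\epsilon_R),
$$
where $R$ is a product of members of $T$ (with repetitions allowed, and possibly a point) and $z$ is an algebraic class on $Y\times R\times R$. These are Hodge classes. Since $\epsilon_{R\times R'}=\epsilon_R\otimes\epsilon_{R'}$, they are stable under cup product, pull-back and push-forward. Using them as correspondences, we obtain a pseudo-abelian rigid tensor category $\mathcal M_T$ of motives, on which cohomology is a faithful functor.

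Write $B_T(Y)$ for the statement $B(Y)$ with ``algebraic'' replaced by ``$T$-algebraic''. The usual formal consequences hold with the usual proofs~\cite{Kle,And}. Namely, $B_T$ is stable under products and implies that the K\"unneth projectors are $T$-algebraic. By the Hodge--Riemann relations, the twists of the motives of the varieties satisfying $B_T$ generate a full subcategory $\mathcal S_T\subset\mathcal M_T$, closed under sums and summands, which is abelian and semisimple.
\end{para}

\begin{lemma}\label{l.Factor}
Suppose that, for each $i\ne\dim Y$, some endomorphism of $h(Y)$ in $\mathcal M_T$ factors through an object of $\mathcal S_T$ and acts as the identity on $H^i(Y)$. Then $B_T(Y)$ holds.
\end{lemma}

\begin{proof}
Insert the $i$-th K\"unneth projector of the intermediate object into the factorization. The result is the $i$-th K\"unneth projector of $Y$. So its image $h^i(Y)$ exists and lies in $\mathcal S_T$. The Lefschetz maps between the $h^i(Y)$, for $i\neq\dim Y$, are then morphisms of a semisimple abelian category which are bijective on cohomology. They are therefore invertible.
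\end{proof}

\begin{definition}
A smooth closed subvariety $j:W'\to W$ is a \emph{Lefschetz subvariety} if $j^*$ is surjective in degrees less than $\dim W'$. A \emph{tower over $X$} is a list $W_0=X,W_1,\dots,W_l$ in which each $W_i$ with $i>0$ is a Lefschetz subvariety of $W_{i'}\times\PP^c$ for some $i'<i$ and $c\ge0$.
\end{definition}

For a Lefschetz subvariety, hard Lefschetz and duality show that $j^*$ is surjective and $j_*$ is injective in every degree other than $\dim W'$. Smooth ample divisors are examples. So is the variety $W$ of Lemma~\ref{l.Cover}, by Sommese's theorem~\cite[Theorem 7.1.1]{Laz}.

\begin{lemma}\label{l.Sub}
If $W'$ is a Lefschetz subvariety of $W$, then $B_T(W)$ implies $B_T(W')$.
\end{lemma}

\begin{proof}
The correspondence $\lambda=j_*j^*$ is a morphism of $\mathcal S_T$, so $\lambda\theta\lambda=\lambda$ for some $\theta$. Then $j^*\theta j_*$ is the identity on $H^i(W')$ for $i\ne\dim W'$, and Lemma~\ref{l.Factor} applies.
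\end{proof}

Let $\mathcal B_T\subset\mathcal M_T$ be the full pseudo-abelian tensor subcategory generated by $\LL^{\pm1}$ and the motives of the members of $T$. Each of its objects is the sum of one with only even cohomology and one with only odd cohomology.

\begin{lemma}\label{l.Split}
Let $C^\bullet$ be a bounded complex in $\mathcal B_T$ which is even in the homotopy category. Then it is homotopy equivalent to a complex with zero differential.
\end{lemma}

\begin{proof}
The spaces of morphisms in $\mathcal B_T$ are finite-dimensional. After cancelling contractible summands, we may therefore assume that every differential $\partial$ lies in the radical. Then $u\partial$ is nilpotent for every morphism $u$ in the opposite direction, and so has trace zero. In other words, $\partial$ lies in the tensor ideal $\mathcal N$ of numerically trivial morphisms. In the homotopy category of $\mathcal B_T/\mathcal N$, our complex becomes $\bigoplus C^i[-i]$, and it is still killed by some $\Lambda^s$.

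Let $A$ be the summand of $C^i$ whose cohomology has parity $i+1$, and let $a=\dim H^*(A)$. The object $A[-i]$ has categorical dimension $-a$, so $\Lambda^s(A[-i])$ has dimension $\binom{-a}{s}$. This must vanish, which forces $a=0$. Thus the cohomology of $C^i$ has parity $i$. The differentials preserve parity, so they are zero.
\end{proof}

\begin{proposition}\label{p.BT}
Assume the hypothesis of Theorem~\ref{t.Cubic}. For every connected $X$, there is a tower $T$ over $X$ such that $B_T(X)$ holds.
\end{proposition}

\begin{proof}
We use induction on $n=\dim X$; there is nothing to prove for finite sets of points. Take $W$ as in Lemma~\ref{l.Cover} and $D$, $Z$, $\wW$ as in~\eqref{p.Pencil}. Let $T$ consist of $X$, $W$, a tower over $D$ given by induction, and $Z$. Then $B_T(D)$ holds, and $h(\wW)$ and $h(D)$ lie in $\mathcal B_T$.

Let $\iota:D\to\wW$ be the inclusion. The weight complexes of $h_c(\wW\setminus D)$ and $h(\wW\setminus D)$ are
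$$
\bigl[h(\wW)\xrightarrow{\iota^*}h(D)\bigr]\qquad\text{and}\qquad
\bigl[h(D)\otimes\LL\xrightarrow{\iota_*}h(\wW)\bigr],
$$
with $h(\wW)$ in degree $0$. The canonical map between them is the identity in that degree.

Let $C$ be as in Theorem~\ref{t.wl}, and regard its weight complex as a complex in $\mathcal M_T$. The bounded homotopy category of $\mathcal B_T$ is closed under summands. So, by property (iii), we may take $C^\bullet$ to be a complex in $\mathcal B_T$. By property (i) and Lemma~\ref{l.Split}, we may take its differential to be zero. By property (ii) and the degeneration in Fact~\ref{f.Weight}, the cohomology of $C^0$ is then concentrated in degree $n$.

The canonical map factors through $C^\bullet$ up to homotopy. In degree $0$, this says that
$$
\id_{h(\wW)}=vu+\gamma\,\iota^*+\iota_*\gamma'
$$
for morphisms of $\mathcal M_T$, where $vu$ factors through $C^0$. The term $vu$ acts by zero on $H^i(\wW)$ for $i\ne n$. The sum of the other two factors through $h(D)\oplus h(D)\otimes\LL\in\mathcal S_T$. So Lemma~\ref{l.Factor} gives $B_T(\wW)$. Since $h(X)$ is a summand of $h(\wW)$, it also gives $B_T(X)$.
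\end{proof}

The next result does not depend on any conjecture. The fractions in its proof are in the spirit of O'Sullivan's fractional closure of a tensor category~\cite{OS}.

\begin{proposition}\label{p.Remove}
Let $T$ be a tower over $X$. If $\epsilon_X$ is algebraic and $B_T(X)$ holds, then every $T$-algebraic class is algebraic. In particular, $B(X)$ holds.
\end{proposition}

\begin{proof}
Let $\mathcal V$ be the class of products of members of $T$ and projective spaces. By Lemma~\ref{l.Sub}, every variety in $\mathcal V$ satisfies $B_T$. Call a class $\xi$ \emph{fractional} if the exterior product $z\times\xi$ is algebraic for some non-zero homogeneous algebraic class $z$ on a variety in $\mathcal V$. Fractional classes are stable under sums, products, pull-back and push-forward. If $z\neq0$ is a homogeneous fractional class on a variety in $\mathcal V$ and $z\times\xi$ is fractional, then so is $\xi$.

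We first show that the sign correspondence of every member of $T$ is fractional. It suffices to pass from $W\in\mathcal V$, with $\epsilon_W$ fractional, to a Lefschetz subvariety $j:W'\to W$. Let $q$ and $\pi$ be the projectors of $H^*(W)$ and $H^*(W')$ onto the degrees of parity opposite to $\dim W'$. We must show that $\pi$ is fractional. The correspondences $a=j^*q$ and $b=qj_*$ are fractional. The image of $a$ is that of $\pi$, and $b=b\pi$ is injective on this image. So $ba$ and $\pi$ have the same rank $\rho$, which we may assume is positive.

For vectors $v_1,\dots,v_\rho\in H^*(W)$, $w\in H^*(W')$ and linear forms $\lambda_1,\dots,\lambda_\rho$ on $H^*(W)$ and $\lambda$ on $H^*(W')$, we have
$$
\det\begin{pmatrix}\lambda_i(bav_j)&\lambda_i(bw)\\ \lambda(av_j)&\lambda(\pi w)\end{pmatrix}=0,
$$
because the $\rho+1$ vectors $av_j$, $\pi w$ lie in a space of dimension $\rho$. Expanding the determinant expresses $\Lambda^\rho(ba)\otimes\pi$ as a linear combination of the maps obtained from $(ba)^{\otimes(\rho-1)}\otimes a\otimes b$ by permuting factors. All the classes involved have the same parity. So these permutations, and those defining $\Lambda^\rho$, are induced up to sign by permutations of the varieties. Thus $\Lambda^\rho(ba)\otimes\pi$ and $\Lambda^\rho(ba)\ne0$ are both fractional, and hence so is $\pi$.

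Now choose a non-zero algebraic class $z$, on some $Y\in\mathcal V$, such that $z\times\epsilon_W$ is algebraic for all $W\in T$. Since $\mathcal S_T$ is semisimple, $z$ pairs non-trivially with a $T$-algebraic class. So there are a product $R$ of members of $T$ and an algebraic class $z'$ on $Y\times R\times R$ such that the correspondence $\phi=\pr_{R\times R*}(z\cup z')$ has degree zero and satisfies
$$
0\ne\int_{R\times R}\phi\cup\epsilon_R=\sum_i\Tr\bigl(\phi\,|\,H^i(R)\bigr).
$$
Thus $\phi$ is not nilpotent, and some polynomial in $\phi$ with rational coefficients and no constant term is a non-zero idempotent $p$.

By construction, $\phi\otimes\epsilon_W$ is algebraic for every $W\in T$. Composing correspondences, we see in turn that $p\otimes\epsilon_W$, $p\otimes\epsilon_R$ and
$$
(p\otimes\epsilon_R)(\epsilon_R\otimes p)=p\epsilon_R\otimes p\epsilon_R
$$
are algebraic. The Lefschetz number of $p\epsilon_R$ is the rank of $p$, which is non-zero. So contracting the first factor with the diagonal of $R$ shows that $p\epsilon_R$ is algebraic. Then $p\epsilon_R\otimes\epsilon_W=(p\epsilon_R\otimes\id)(p\otimes\epsilon_W)$ is algebraic. Contracting once more, we find that $\epsilon_W$ is algebraic for every $W\in T$.
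\end{proof}

Propositions~\ref{p.BT} and~\ref{p.Remove} together prove that the hypothesis of Theorem~\ref{t.Cubic} implies statement (ii) of Theorem~\ref{t.Main}.

\section{Hodge conjecture}\label{s.HC}

In this section we deduce statement (iii) of Theorem~\ref{t.Main} from statement (ii). We use two known results. The first is due to Abdulali~\cite{Abd}, and the second to Deligne~\cite{Del} and Andr\'e~\cite{And}. For short proofs, see \cite[Proposition 1, Theorem 3 and Remark 3]{Mi1}.

\begin{fact}\label{f.VHC}
Let $f:\mathcal A\to S$ be an abelian scheme over a smooth connected complex variety. Say that $f$ satisfies the \emph{variational Hodge conjecture} if every global section of $R^{2p}f_*\QQ$ which is algebraic at one point is algebraic at every point.
\begin{enumerate}
\item If $S$ is projective and $B(\mathcal A)$ holds, then $f$ satisfies the variational Hodge conjecture.
\item If every abelian scheme satisfies the variational Hodge conjecture, then the Hodge conjecture holds for all abelian varieties.
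\end{enumerate}
\end{fact}

We cannot apply statement (ii) directly, since $\epsilon_{\mathcal A}$ is not known to be algebraic in general. It is algebraic, however, when the monodromy has no first cohomology.

\begin{lemma}\label{l.Rigid}
Let $f:\mathcal A\to S$ be an abelian scheme over a smooth projective surface. If $H^1(S,R^jf_*\QQ)=0$ for all $j$, then $\epsilon_{\mathcal A}$ is the class of the graph of $[-1]$.
\end{lemma}

\begin{proof}
By duality, $H^3(S,R^jf_*\QQ)=0$ as well. So the graded pieces of the Leray filtration of $H^k(\mathcal A)$ are groups $H^{k-j}(S,R^jf_*\QQ)$ with $k-j$ even. The involution $[-1]$ acts on each of them by $(-1)^j=(-1)^k$.
\end{proof}

To reach this situation we tensor with a totally real field, as Andr\'e did in~\cite[\S6.3]{And} in order to obtain complete curves.

\begin{proposition}\label{p.VHC}
Statement (ii) of Theorem~\ref{t.Main} implies that every abelian scheme satisfies the variational Hodge conjecture.
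\end{proposition}

\begin{proof}
Let $\zeta$ be a section of $R^{2p}f_*\QQ$ which is algebraic at one point. By the theorem of the fixed part, it is a Hodge class everywhere. On the universal cover of the base, identify the rational first homology of the fibers with a fixed space $V$, polarized by $\psi$. Let $G$ be the simply connected cover of the derived group of the generic Mumford--Tate group; it has no compact $\QQ$-simple factor. The period map takes values in the Hermitian symmetric domain $\mathcal D$ of $G$, and $\zeta$ is a $G$-invariant alternating form on $V$. Each $x\in\mathcal D$ defines an abelian variety $A_x$ up to isogeny. It suffices to show that, if $\zeta$ is algebraic on $A_x$, then it is algebraic on $A_{x'}$ for every $x'\in\mathcal D$. We may assume that $\mathcal D$ is not a point.

Write $G=\prod\Res_{F_i/\QQ}G_i$ with $G_i$ absolutely almost simple. Choose a totally real cubic field $F$ linearly disjoint from every $F_i$. The group $G'=\Res_{F/\QQ}G_F$ acts on $V'=V\otimes F$, preserving $\Tr_{F/\QQ}\psi_F$ and $\zeta'=\Tr_{F/\QQ}\zeta_F$. Its symmetric domain is $\mathcal D^3$. Let $\Gamma\subset G'(\QQ)$ be a sufficiently small arithmetic subgroup which is a product over the $\QQ$-simple factors. Then $\Gamma\backslash\mathcal D^3$ is a smooth quasi-projective variety carrying a polarized abelian scheme with first homology $V'$, and $\zeta'$ is a flat class on it.

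The fiber at $(x,x,x)$ has Hodge structure $H_1(A_x,\QQ)\otimes F$, so it is isogenous to $A_x^3$. We claim that $\zeta'$ is algebraic there if and only if $\zeta$ is algebraic on $A_x$. Indeed, $\zeta'$ restricts to $3\zeta$ on $V\otimes1$. Conversely, $\zeta'=\sum_\sigma(1\otimes\sigma)^*\zeta$, where $\sigma$ runs over the real embeddings of $F$, and each $1\otimes\sigma$ lies in $\Hom(A_x^3,A_x)\otimes\RR$. The class $u^*\zeta$ depends polynomially on $u$. So, if $\zeta$ is algebraic, the rational class $\zeta'$ lies in the real span of the algebraic classes, and is therefore algebraic.

By the choice of $F$, each $\QQ$-simple factor of $G'$ has at least three non-compact real factors. This has two consequences. First, $\Gamma$ is a product of irreducible lattices of real rank at least $2$. By a theorem of Margulis~\cite[Chapter IX]{Mar}, such a lattice has vanishing $H^1$ with coefficients in every finite-dimensional representation over $\QQ$. The same then holds for $\Gamma$, by the Hochschild--Serre sequence. Second, the boundary of the Baily--Borel compactification~\cite{BB} has codimension at least $3$, because a proper rational parabolic subgroup of a $\QQ$-simple factor is proper in each of its real factors.

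Intersect the compactification with general hypersurfaces of large degree through the images of $(x,x,x)$ and $(x',x',x')$. We obtain a smooth projective surface $S\subset\Gamma\backslash\mathcal D^3$ containing both points. By the Lefschetz theorem for quasi-projective varieties~\cite[Part II, \S1.2]{GM}, $S$ is connected and $\pi_1(S)=\Gamma$. So the restriction $\mathcal A\to S$ of the abelian scheme satisfies the hypothesis of Lemma~\ref{l.Rigid}. Statement (ii) now gives $B(\mathcal A)$. By Fact~\ref{f.VHC}(i), $\zeta'$ is algebraic at $(x',x',x')$, and so $\zeta$ is algebraic on $A_{x'}$.
\end{proof}

By Fact~\ref{f.VHC}(ii), statement (iii) follows. This finishes the proof of Theorem~\ref{t.Cubic} and, together with \S\ref{s.Det}, that of Theorem~\ref{t.Main}.

\end{document}
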